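\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemmaA}{Lemma}
\renewcommand{\thelemmaA}{\Alph{lemmaA}}
\numberwithin{equation}{section}

\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newenvironment{steps}{\begin{enumerate}[label=\textnormal{\bfseries Step \arabic*.},leftmargin=0pt,labelsep=*,itemindent=*,itemsep=8pt,topsep=8pt]}{\end{enumerate}}

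\title[Knotted vortices and antivortices]{Knotted vortices and antivortices of Ginzburg--Landau minimizers in a uniform magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the zero set of global minimizers of the magnetic Ginzburg--Landau energy of a homogeneous convex superconductor in a uniform applied field. For every value of the Ginzburg--Landau parameter and every link, we construct an open set of strictly convex three-dimensional samples in which, just below the transition temperature, the minimizer is unique up to gauge and has closed vortex lines forming that link. The same link appears in the lowest eigenfunction of the magnetic Neumann Laplacian, which answers the ground-state version of Berry's question on knotted zeros. In the plane, for a sufficiently large Ginzburg--Landau parameter, we obtain minimizers of total degree $n$ with exactly $n(n+1)/2$ vortices and $n(n-1)/2$ antivortices. Thus antivortices occur at equilibrium without any symmetry of the sample, and the number of vortices can be quadratic in the flux. The main step is to prescribe the profile of the ground state inside the core of a giant vortex by deforming the boundary.
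\end{abstract}
\maketitle

\section{Introduction}

In the theory of Ginzburg and Landau \cite{GL}, a superconductor is described by a complex order parameter and a magnetic potential, and its equilibrium state minimizes a free energy. The zeros of the order parameter are the vortices. They are typically points in the cross-section of a long cylinder, and curves in a three-dimensional body.

When the material is homogeneous and the applied field is uniform, the usual picture of equilibrium is simple. Vortices are present in order to carry the applied flux. They should therefore all turn in the direction imposed by the field, their number should be at most of the order of the flux, and in three dimensions they should run from boundary to boundary. A closed loop is expected to shrink, and an antivortex to annihilate with a vortex.

In this paper we ask whether energy minimality really imposes these restrictions. We show that it imposes none of them, even on convex samples arbitrarily close to a ball or a disk.

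\subsection{The Ginzburg--Landau model near the transition}

Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a bounded Lipschitz domain, assumed smooth and simply connected if $d=2$. Let $F=\frac12(-x_2,x_1,0)$, with the last entry omitted in the plane, so that $bF$ generates a uniform field of intensity $b>0$. Writing $\nabla_A=\nabla-iA$, we consider
\begin{equation}\label{GL}
GL_\mu(u,a)=\int_\Omega\Big(|\nabla_{bF+a}u|^2-\mu|u|^2+\frac12|u|^4\Big)+\kappa^2\|a\|_{\cA}^2 .
\end{equation}
Here $u\in H^1(\Omega,\C)$ is the \emph{order parameter}, $\kappa>0$ is the \emph{Ginzburg--Landau parameter}, and $\mu$ is proportional to $T_c-T$, where $T$ is the temperature and $T_c$ is its critical value in zero field. The induced potential $a$ belongs to the Hilbert space
\begin{align*}
\cA&=\{a\in\dot H^1(\R^3,\R^3)\mid\diver a=0\},&\|a\|_\cA&=\|\curl a\|_{L^2(\R^3)},&&d=3,\\
\cA&=\{a\in H^1(\Omega,\R^2)\mid\diver a=0,\ a\cdot\nu=0\},&\|a\|_\cA&=\|\curl a\|_{L^2(\Omega)},&&d=2,
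\end{align*}
where $\nu$ is the outer normal. This choice fixes the gauge up to multiplication of $u$ by a constant phase.

For $\mu>0$, dividing $u$ by $\sqrt\mu$ and dilating $\Omega$ by $\sqrt\mu/\kappa$ turns \eqref{GL}, up to additive and positive multiplicative constants, into the familiar functional
$$
\int\Big(|\nabla_A\psi|^2+\frac{\kappa^2}2(1-|\psi|^2)^2\Big)+\int|\curl A-H_{\rm ex}|^2,\qquad |H_{\rm ex}|=\frac{\kappa^2b}\mu .
$$

The stability of the normal state $(0,0)$ is governed by the operator $H=-\nabla_{bF}^2$ with the Neumann condition $\nu\cdot\nabla_{bF}u=0$. We denote its lowest eigenvalue by $\lambda=\lambda(\Omega,b)$. The term \emph{ground state} refers to a corresponding eigenfunction, and \emph{minimizer} always means a global minimizer of \eqref{GL}.

\subsection{Historical background}

The picture described above has been confirmed in several asymptotic regimes. For large $\kappa$ and fields near the first critical field, the vortices of planar minimizers have degree $+1$ \cite{SS}, and in three dimensions they follow curves selected by an isoflux problem \cite{RSS}. Near the transition to the normal state the relevant object is the ground state of $H$; see \cite{FH}. In a disk it is a \emph{giant vortex}, with a single zero of high degree \cite{SJ,BPT,HL}.

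Chibotaru, Ceulemans, Bruyndoncx, and Moshchalkov \cite{CCBM} found numerically that the ground state of a square can have an antivortex at its center, forced by the fourfold symmetry. The stability of such states in the nonlinear model, and their sensitivity to defects, have been the subject of many further computations, among them \cite{MK,MFDM,GMP}. We know of no proof that a minimizer in a uniform field can contain an antivortex.

In three dimensions, Nelson \cite{Nelson} proposed that vortex lines may become entangled. Enciso and Peralta-Salas \cite{EP24} constructed solutions of the Ginzburg--Landau equations with entangled vortex lines of arbitrary complexity. This is the closest earlier work, and it concerns solutions of the equations rather than minimizers. Closed and knotted loops in ordinary superconductors are generally regarded as unstable; see the discussion in \cite{RGB}.

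There is a parallel question in the linear theory. Berry \cite{Berry} asked which knots and links occur as zeros of bound states of a quantum system. Enciso, Hartley, and Peralta-Salas \cite{EHP} showed that every link occurs in a highly excited state of the harmonic oscillator. Their argument uses the large multiplicity of high eigenvalues. It is therefore unavailable for a simple lowest eigenvalue, where the eigenfunction is determined by the domain.

\subsection{Main results}

A \emph{link} is a finite union of disjoint smooth simple closed curves in $\R^3$.

\begin{definition}
A smooth complex function $u$ \emph{realizes} the link $L$ if some link isotopic to $L$ is a union of connected components of $\{u=0\}$, and $du$ has real rank two at each of its points.
\end{definition}

For $\delta\in(0,1]$, let $E_\delta=\{x_1^2+x_2^2+\delta^{-2}x_3^2<1\}$. A smooth domain is called strictly convex if its boundary has positive principal curvatures. In our two theorems, $C_0$ is an absolute constant.

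\begin{theorem}\label{thm:knots}
For every link $L$ there exists $b_L>0$ with the following property. For every $\delta\in(0,1]$ and all but countably many $b\geq b_L$, each $C^\infty$ neighborhood of $E_\delta$ contains a smooth strictly convex domain $\Omega$ such that:
\begin{enumerate}[label=\textnormal{\bfseries(\alph*)}]
\item The eigenvalue $\lambda$ is simple and the ground state realizes $L$.
\item If $\kappa\geq C_0b^{1/2}\delta^{1/3}$, there exists $\mu_0>\lambda$ such that, for all $\mu\in(\lambda,\mu_0)$, the minimizer of $GL_\mu$ is unique up to a constant phase, and its order parameter realizes $L$.
\item Both statements remain true, with $\mu_0$ depending on the data, for all field intensities close to $b$ and all smooth domains $C^2$-close to $\Omega$.
\end{enumerate}
\end{theorem}

\begin{remark}
Since $b_L$ does not depend on $\delta$, the theorem applies to \emph{every} $\kappa>0$: choose $\delta$ small and then $b\in[b_L,b_L+1]$. For large $\kappa$ one may take $\delta=1$, so that the sample is arbitrarily close to a ball.
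\end{remark}

We next turn to the plane, with complex coordinate $w=x_1+ix_2$. A zero is \emph{nondegenerate} if the Jacobian does not vanish there. It is then a vortex or an antivortex according to whether its degree is $+1$ or $-1$.

\begin{theorem}\label{thm:anti}
Let $n\geq1$, and let $p$ be the sum of $w^n$ and a complex harmonic polynomial of degree less than $n$. Assume that the zeros of $p$ are nondegenerate. There exists $b\in(2n,2n+C_0\sqrt n)$ for which each $C^\infty$ neighborhood of the unit disk contains a smooth strictly convex domain $\Omega$ such that:
\begin{enumerate}[label=\textnormal{\bfseries(\alph*)}]
\item The eigenvalue $\lambda$ is simple. The zeros of the ground state in $\overline\Omega$ are interior, nondegenerate, and in degree-preserving bijection with those of $p$.
\item If $\kappa\geq C_0\sqrt n$, there exists $\mu_0>\lambda$ such that, for all $\mu\in(\lambda,\mu_0)$, the minimizer of $GL_\mu$ is unique up to a constant phase, and its zeros are as in \textnormal{(a)}.
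\item Both statements remain true, with $\mu_0$ depending on the data, for all field intensities close to $b$ and all smooth domains $C^2$-close to $\Omega$.
\end{enumerate}
For a suitable $p$, there are exactly $n(n+1)/2$ vortices and $n(n-1)/2$ antivortices.
\end{theorem}

\begin{remark}
The applied flux, divided by $2\pi$, is $n+O(\sqrt n)$. The number of zeros is thus asymptotic to the square of the number of flux quanta. For ground states on domains close to the disk, the count $n^2$ cannot be exceeded; see Remark~\ref{rem:sharp}.
\end{remark}

For thin films the restriction on $\kappa$ disappears.

\begin{corollary}\label{cor:film}
Let $\kappa>0$ and $n\geq2$. There exist $b>0$ and a strictly convex planar domain $\omega$ such that the following holds in $\Omega=\omega\times(-\sigma,\sigma)$ for all small $\sigma>0$. For $\mu$ slightly larger than $\lambda$, the minimizer is unique up to a constant phase, and it has at least $n(n-1)/2$ antivortices on every horizontal plane with $|x_3|\leq\sigma/2$.
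\end{corollary}

The proofs start from a giant vortex of large degree $n$, which vanishes to order $n$ on the symmetry axis. A very small deformation of the boundary creates components of lower angular momentum, and these dominate near the axis. In three dimensions we show, by an obstruction at the pole of the spheroid, that the components of positive angular momentum can be prescribed to finite order. We then show that these components suffice to produce every link.

The idea of obtaining knots by unfolding a vortex of high order goes back to Berry and Dennis \cite{BD}. Combining shape derivatives with unique continuation is a classical device \cite{Henry}. We also use the construction of linked zeros from \cite{EP13,EHP} and a polynomial of Wilmshurst \cite{Wil}.

We emphasize that the structures obtained are small and lie in a region where $|u|$ is small. We do not estimate the temperature interval $(\lambda,\mu_0)$, and in Theorem~\ref{thm:knots} the zero set may have further components.

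\section{Preliminaries}

We first fix notation and state the known results that we use. We then compute the response of the ground state to a change of domain, and compare minimizers with ground states. The norm of $L^p(\Omega)$ is written $\|\cdot\|_p$, and $\langle f,g\rangle=\int_\Omega\bar fg$.

\subsection{Angular momentum}

Let $(r,\theta,z)$ be cylindrical coordinates, and set
$$
v_m=\frac{br}2-\frac mr,\qquad m\in\Z .
$$
A function of the form $U(r,z)e^{im\theta}$ is said to lie in \emph{sector $m$}. A smooth function in sector $m$ is $O(|x|^{|m|})$ at the origin. We use the notation $O(|x|^k)$ for smooth functions only, so that the gradient is then $O(|x|^{k-1})$.

On a disk or a spheroid, $H$ preserves each sector, and its quadratic form there is $\int(|\nabla U|^2+v_m^2|U|^2)$. The lowest eigenvalue $\lambda_m(b)$ in sector $m$ is simple, with a positive profile $U$, and is therefore real-analytic in $b$. Moreover, $\lambda_{-m}=\lambda_m+2bm$.

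In $\R^3$, for $j\geq|m|$, the homogeneous harmonic polynomials of degree $j$ in sector $m$ form a line, spanned by a polynomial $Y_{jm}$. We recall that no nonzero harmonic polynomial is divisible by $x_1^2+x_2^2+x_3^2$.

\subsection{Known results}

The first statement is a case of Thom's isotopy theorem \cite[Theorem 20.2]{AR}.

\begin{lemmaA}\label{lem:thom}
If $f$ realizes $L$, then so does every smooth function that is sufficiently $C^1$-close to $f$ on a neighborhood of the corresponding components of $\{f=0\}$.
\end{lemmaA}

The second is Walsh's approximation theorem; see \cite[Section 2.6]{AG}.

\begin{lemmaA}\label{lem:walsh}
Let $K\subset\R^3$ be compact with connected complement. Every function harmonic near $K$ is a uniform limit on $K$ of harmonic polynomials.
\end{lemmaA}

The third is contained in \cite[Theorems 1.1 and 1.2, Section 3]{HL}.

\begin{lemmaA}\label{lem:HL}
For the unit disk, there is a strictly increasing sequence $(\beta_n)_{n\geq0}$ such that, for $n\geq1$ and $b\in(\beta_{n-1},\beta_n)$, the eigenvalue $\lambda$ is simple and the ground state lies in sector $n$. In addition, $\lambda_n(b)<b$ whenever $b>2n$, and
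$$
2(n+1)<\beta_n=2n+1+\sqrt{1+4\lambda_n(\beta_n)} .
$$
\end{lemmaA}

\subsection{Variation of the domain}\label{sec:shape}

Let $\Omega_0$ be smooth, and suppose that $\lambda=\lambda(\Omega_0,b)$ is simple, with ground state $u_0$. Pulling the eigenvalue problem back to $\Omega_0$ and using the implicit function theorem and elliptic estimates, one obtains two standard facts.

First, simplicity persists under small changes of $b$ and $C^2$-small changes of the domain, and the pulled-back ground state varies continuously in $C^1(\overline\Omega_0)$. In view of Lemma~\ref{lem:thom}, part (a) of each main theorem is therefore an open condition.

Second, let $\Phi_t={\rm id}+\sum_jt_jX_j$, where the $X_j$ are finitely many smooth vector fields vanishing on a closed ball $B\subset\Omega_0$ centered at the origin. For small $t$, one can choose ground states $u_t$ of $\Omega_t=\Phi_t(\Omega_0)$ so that $t\mapsto u_t\circ\Phi_t$ is smooth with values in every $C^k(\overline\Omega_0)$.

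For a single field $X$, the function
$$
u'=\partial_t(u_t\circ\Phi_t)|_{t=0}-X\cdot\nabla u_0
$$
is smooth on $\overline\Omega_0$, and equals $\partial_tu_t|_{t=0}$ on $B$. Put
$$
q(\phi,f)=\int_{\Omega_0}\big(\overline{\nabla_{bF}\phi}\cdot\nabla_{bF}f-\lambda\bar\phi f\big).
$$
Differentiating the weak eigenvalue equation on $\Omega_t$, with a fixed smooth test function $\phi$, gives
\begin{equation}\label{hadamard}
q(\phi,u')=\lambda'\langle\phi,u_0\rangle-\int_{\partial\Omega_0}(X\cdot\nu)\big(\overline{\nabla_{bF}\phi}\cdot\nabla_{bF}u_0-\lambda\bar\phi u_0\big),
\end{equation}
where $\lambda'$ is the derivative of the eigenvalue.

Now let $\Omega_0$ be the disk or a spheroid, and let $u_0=Ue^{in\theta}$ with $U$ real and $n\geq1$. For the spheroid, let $\Gamma$ be the open meridian $\{\theta=0\}$ of the boundary, parametrized by the arclength $s$ from the north pole. For the disk, $\Gamma$ is the point $w=1$. In that case integration over $\Gamma$ means evaluation, and $s$-derivatives are omitted.

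\begin{lemma}\label{lem:response}
Let $m<n$, let $h\in C_c^\infty(\Gamma,\C)$, and suppose that $X\cdot\nu=2\re(he^{i(m-n)\theta})$. Then $u'=f_h+O(|x|^n)$, where $f_h$ lies in sector $m$, depends $\C$-linearly on $h$, and solves $(H-\lambda)f_h=0$ in $\Omega_0$. For every smooth $\phi$ in sector $m$ with boundary values $ge^{im\theta}$,
\begin{equation}\label{response}
q(\phi,f_h)=-2\pi\int_\Gamma h\,\big(\bar g_sU_s+(v_mv_n-\lambda)\bar gU\big)\,r\,ds .
\end{equation}
\end{lemma}

\begin{proof}
Taking $\phi=u_0$ in \eqref{hadamard} and integrating in $\theta$ shows that $\lambda'=0$. The boundary integral in \eqref{hadamard} vanishes for $\phi$ in any sector other than $m$ and $2n-m$. Since $q$ is coercive on each sector other than $n$, the function $u'$ has components only in the sectors $m$, $n$, and $2n-m$. The last two are $O(|x|^n)$.

Let $f_h$ be the component in sector $m$. Because $\nu\cdot\nabla_{bF}u_0=0$, we have on the boundary
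$$
\overline{\nabla_{bF}\phi}\cdot\nabla_{bF}u_0=e^{i(n-m)\theta}(\bar g_sU_s+v_mv_n\bar gU).
$$
This gives \eqref{response}, which determines $f_h$ by coercivity and implies the remaining assertions.
\end{proof}

\subsection{Minimizers near the transition}

Let $S_\Omega$ be the norm of the embedding $\cA\subset L^4(\Omega)$. For $d=3$, the inequalities of H\"older and Sobolev give
\begin{equation}\label{S3}
S_\Omega\leq C|\Omega|^{1/12}
\end{equation}
with $C$ absolute. For $d=2$, the constant $S_\Omega$ is uniformly bounded over convex domains lying between the disks of radii $1/2$ and $2$. Indeed, $a=\nabla^\perp\varphi$ with $\varphi=0$ on $\partial\Omega$, so $a$ has mean zero, and convexity gives $\|\nabla a\|_2\leq\|\curl a\|_2$.

The next proposition uses a standard bifurcation argument; compare \cite{BPT}. We include the proof because we need an explicit condition on $\kappa$.

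\begin{prop}\label{prop:onset}
Suppose that $\lambda$ is simple, with ground state $u_0$, $\|u_0\|_2=1$, and that
\begin{equation}\label{cond}
\kappa^2>2\lambda|\Omega|^{1/2}S_\Omega^2 .
\end{equation}
For $\mu\leq\lambda$, the normal state is the only minimizer. For $\mu>\lambda$ close to $\lambda$, the minimizer $(u,a)$ is unique up to a constant phase, and
$$
\frac{u}{\langle u_0,u\rangle}\longrightarrow u_0\quad\text{as }\mu\downarrow\lambda ,
$$
in $C^1_{\rm loc}(\Omega)$ if $d=3$ and in $C^1(\overline\Omega)$ if $d=2$.
\end{prop}

\begin{proof}
We divide the argument into three steps.
\begin{steps}
\item {\bf Localization of minimizers.}

From $\sqrt\lambda\|u\|_2\leq\|\nabla_{bF+a}u\|_2+\|au\|_2$ we obtain
\begin{align*}
\|\nabla_{bF+a}u\|_2^2&\geq\lambda\|u\|_2^2-2\sqrt\lambda\|u\|_2\|au\|_2\\
&\geq\lambda\|u\|_2^2-2\sqrt\lambda\,|\Omega|^{1/4}S_\Omega\|u\|_4^2\|a\|_\cA .
\end{align*}
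By \eqref{cond}, there is $c>0$ such that
\begin{equation}\label{coercive}
GL_\mu(u,a)\geq(\lambda-\mu)\|u\|_2^2+c\big(\|u\|_4^4+\|a\|_\cA^2\big).
\end{equation}
This settles the case $\mu\leq\lambda$. It also shows that minimizing sequences are bounded, so minimizers exist for every $\mu$.

Let $\mu>\lambda$. Small multiples of $(u_0,0)$ have negative energy. Hence a minimizer has $u\not\equiv0$, and \eqref{coercive} gives $\|u\|_4^2+\|a\|_\cA\leq C(\mu-\lambda)$. Negativity of the energy also yields $\|\nabla_{bF+a}u\|_2\leq\sqrt\mu\|u\|_2$. Consequently,
$$
\|\nabla_{bF}u\|_2\leq\sqrt\mu\|u\|_2+C\|a\|_\cA\big(\|\nabla_{bF}u\|_2+\|u\|_2\big),
$$
so the Rayleigh quotient of $u$ tends to $\lambda$ as $\mu\downarrow\lambda$.

Since $\lambda$ is simple and isolated, after a change of phase we may write
$$
u=\sqrt\tau\,f,\qquad a=\tau\alpha,\qquad\langle u_0,f\rangle=1,\qquad\tau>0,
$$
where $\tau\to0$ and $f\to u_0$ in $H^1(\Omega)$, uniformly over all minimizers.

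\item {\bf Uniqueness.}

With $A=bF+\tau\alpha$, the Euler--Lagrange equations read
\begin{align}
\langle\nabla_A\phi,\nabla_Af\rangle+\langle\phi,(\tau|f|^2-\mu)f\rangle&=0&&\forall\phi\in H^1(\Omega,\C),\label{EL1}\\
\kappa^2(\alpha,\beta)_\cA-\int_\Omega\beta\cdot\im(\bar f\nabla_Af)&=0&&\forall\beta\in\cA.\label{EL2}
\end{align}
By \eqref{EL2}, $\alpha$ is bounded in $\cA$. It then converges to the solution $\alpha_0$ of \eqref{EL2} with $f=u_0$ and $A=bF$.

Regard \eqref{EL1}--\eqref{EL2} as a smooth equation for $(f-u_0,\alpha,\mu)$ in $(H^1\cap u_0^\perp)\times\cA\times\C$, with real parameter $\tau$. At $\tau=0$ and $(0,\alpha_0,\lambda)$, its linearization is triangular, with diagonal blocks
$$
(\dot f,\dot\mu)\mapsto(H-\lambda)\dot f-\dot\mu u_0,\qquad\dot\alpha\mapsto\kappa^2\dot\alpha .
$$
Both are isomorphisms. The nearby solutions thus form a single smooth curve parametrized by $\tau$, and by the above it contains all the normalized minimizers. Taking $\phi=f$ in \eqref{EL1} shows that $\mu(\tau)$ is real.

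Differentiating \eqref{EL1} with $\phi=u_0$ and using \eqref{EL2}, we find
$$
\mu'(0)=\|u_0\|_4^4-2\kappa^2\|\alpha_0\|_\cA^2 .
$$
Now $\kappa^2\|\alpha_0\|_\cA\leq S_\Omega\sqrt\lambda\|u_0\|_4$ and $1\leq|\Omega|^{1/2}\|u_0\|_4^2$. Therefore \eqref{cond} gives $\mu'(0)>0$. Hence $\mu$ determines $\tau$, and the normalized minimizer is unique.

\item {\bf Convergence.}

The current $\im(\bar f\nabla_Af)$ is bounded in $L^{3/2}(\Omega)$. If $d=3$, equation \eqref{EL2} says that $-\kappa^2\Delta\alpha$ is the Leray projection of this current extended by zero. Thus $\alpha$ is bounded in $W^{2,3/2}_{\rm loc}(\R^3)$, and hence in $L^p(\Omega)$ for all $p<\infty$. If $d=2$, this last bound follows directly from the embedding of $H^1$.

Since $\diver a=0$, equation \eqref{EL1} gives
$$
Hf=\mu f-\tau|f|^2f-2ia\cdot\nabla_{bF}f-|a|^2f .
$$
The right-hand side is bounded in $L^p$ for $p<2$. Hence $f$ is bounded in $W^{2,p}_{\rm loc}$ for these $p$, and a second application of the equation bounds it in $W^{2,4}_{\rm loc}$. If $d=2$, these estimates hold up to the boundary, because $a\cdot\nu=0$ and so $\nu\cdot\nabla_{bF}f=0$. Compactness gives the stated convergence. Further iteration shows that minimizers are smooth in $\Omega$.\qedhere
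\end{steps}
\end{proof}

\section{Knotted vortices}

This section contains the proof of Theorem~\ref{thm:knots}, which rests on three lemmas.

\subsection{Giant vortices in spheroids}

\begin{lemma}\label{lem:spheroid}
For every integer $N\geq0$ there exists $b_N$ such that the following holds. For every $\delta\in(0,1]$ and all but countably many $b\geq b_N$, the eigenvalue $\lambda(E_\delta,b)$ is simple and smaller than $0.9\,b$, and the ground state lies in a sector $n>N$.
\end{lemma}

\begin{proof}
Let $\lambda_m^\delta(b)$ be the lowest eigenvalue in sector $m$ on $E_\delta$. Negative sectors do not contain ground states. For $m\geq0$, the analytic functions $\lambda_m^\delta$ take distinct values at $b=0$, where they are strictly increasing in $m$. They therefore take distinct values for all but countably many $b$, which proves simplicity.

For the upper bound, let $y=\sqrt b(1-r)$, let $m$ be an integer nearest to $b/2-\sqrt b$, and use the trial function $(3-y)_+e^{im\theta}$. Its Rayleigh quotient does not depend on $\delta$. On its support $v_m=\sqrt b(1-y)+O(1)$, and the height of $E_\delta$ is asymptotically proportional to $\sqrt y$. After division by $b$, the quotient therefore tends to
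$$
\frac{\int_0^3\big(1+(1-y)^2(3-y)^2\big)\sqrt y\,dy}{\int_0^3(3-y)^2\sqrt y\,dy}=\frac{35}{72}+\frac4{11}<0.9 .
$$

It remains to prove that $\lambda_m^\delta>0.9\,b$ for $0\leq m\leq N$ and large $b$. Stretching the variable $z$ shows that $\lambda_m^\delta\geq\lambda_m^1$, so we work in the ball $E_1$. We may assume that $\lambda_m^1\leq b$. Let $U$ be the corresponding real profile, with $\|U\|_2=1$. Constants below depend only on $N$.

Since $v_m^2\geq b^2r^2/4-bN$, we have $\|\nabla U\|_2^2\leq b$ and $\|rU\|_2^2\leq C/b$. Testing the eigenvalue equation with $r^2U$ gives
$$
\int_{E_1}\big(|\nabla(rU)|^2+v_m^2r^2U^2\big)=\lambda_m^1\|rU\|_2^2+1\leq C,
$$
whence $\|r^2U\|_2\leq C/b$. It follows that
$$
\int_{\partial E_1}r^2U^2=\int_{E_1}\diver(r^2U^2x)=5\|rU\|_2^2+2\int_{E_1}r^2U\,x\cdot\nabla U\leq\frac C{\sqrt b}.
$$
Finally, $\diver(v_me_r)=b$ off the axis, and $U$ vanishes on the axis if $m\geq1$. Integrating by parts, we obtain
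$$
\lambda_m^1=b+\int_{E_1}\big((U_r+v_mU)^2+U_z^2\big)-\int_{\partial E_1}\Big(\frac{br^2}2-m\Big)U^2\geq b-C\sqrt b .
$$
This proves the lemma.
\end{proof}

\subsection{Control from the boundary}

\begin{lemma}\label{lem:control}
Suppose that $\lambda(E_\delta,b)$ is simple, with ground state in sector $n$. Let $1\leq m<n$ and $j\geq m$. There exists $h\in C_c^\infty(\Gamma,\C)$ such that
$$
f_h=Y_{jm}+O(|x|^{j+1}).
$$
\end{lemma}

\begin{proof}
For a polynomial $p$, let $\bar p$ be obtained by conjugating its coefficients. Set $\ell_k(f)=\overline{Y}_{km}(\partial)f(0)$ for $m\leq k\leq j$, and note that $\ell_k(Y_{km})>0$. We claim that the linear map
$$
h\mapsto(\ell_m(f_h),\dots,\ell_j(f_h))
$$
is onto $\C^{j-m+1}$.

The claim implies the lemma. Indeed, choose $h$ with $\ell_k(f_h)=0$ for $k<j$ and $\ell_j(f_h)=\ell_j(Y_{jm})$. Since $(H-\lambda)f_h=0$, the first nonzero homogeneous Taylor term of $f_h$ is harmonic. It lies in sector $m$, so it is a multiple of some $Y_{km}$. The choice of $h$ forces it to be $Y_{jm}$.

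Suppose that the claim is false. Then there is a nonzero harmonic polynomial $p$ in sector $m$ such that $\bar p(\partial)f_h(0)=0$ for every $h$.
\begin{steps}
\item {\bf An equation on the meridian.}

The distribution $T=p(-\partial)\delta_0$, where $\delta_0$ is the Dirac mass, lies in sector $m$. As $H-\lambda$ is invertible in that sector, the Neumann problem $(H-\lambda)G=T$ has a solution there. To construct it, take a compactly supported solution modulo smooth functions, project it on the sector, and remove the error with the resolvent. The function $G$ is smooth on $\overline{E_\delta}\setminus\{0\}$.

Let $\chi\in C_c^\infty(E_\delta)$ be radial and equal to $1$ near the origin, and put $\phi=(1-\chi)G$. The distribution $(H-\lambda)(\chi G)$ annihilates $f_h$, and $\phi$ satisfies the Neumann condition. Hence
$$
q(\phi,f_h)=\langle(H-\lambda)\phi,f_h\rangle=\langle T,f_h\rangle=\bar p(\partial)f_h(0)=0 .
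$$
Write $G=ge^{im\theta}$ on the boundary. Since $h$ is arbitrary, \eqref{response} gives
\begin{equation}\label{ode}
g_sU_s+(v_mv_n-\lambda)gU=0\quad\text{on }\Gamma .
\end{equation}

\item {\bf The obstruction at the pole.}

The boundary and the coefficients are analytic, so $u_0$ and $G$ extend analytically across the boundary \cite{MN}. In particular, $U$ and $g$ are analytic functions of $s$, also at $s=0$. The function $U$ does not vanish identically on $\Gamma$, since otherwise $u_0$ would have zero Cauchy data.

Assume that $g\not\equiv0$. Then
$$
U=c_1s^k+O(s^{k+1}),\qquad g=c_2s^l+O(s^{l+1}),\qquad c_1c_2\neq0,\quad k,l\geq0 .
$$
Since $r=s+O(s^3)$, we have $v_mv_n=mn\,s^{-2}+O(1)$. The coefficient of $s^{k+l-2}$ in \eqref{ode} is therefore $c_1c_2(kl+mn)$. It is nonzero because $m\geq1$, and this contradiction shows that $g\equiv0$.

\item {\bf Contradiction.}

Now $G$ has zero Cauchy data on the boundary, and by analyticity it vanishes on $E_\delta\setminus\{0\}$. Thus $G=Q(-\partial)\delta_0$ for a nonzero polynomial $Q$. Comparing the terms of highest order in $(H-\lambda)G=T$, we see that the top homogeneous part of $p$ is divisible by $x_1^2+x_2^2+x_3^2$. This is impossible, as $p$ is harmonic.\qedhere
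\end{steps}
\end{proof}

\subsection{Links with positive angular momentum}

Lemma~\ref{lem:control} reaches only the space
$$
\cP=\operatorname{span}\{Y_{jm}\mid1\leq m\leq j\},
$$
all of whose elements vanish on the axis. Away from the axis, this space is nevertheless large enough.

\begin{lemma}\label{lem:poly}
Every link $L$ is realized by a polynomial in $\cP$.
\end{lemma}

\begin{proof}
\leavevmode
\begin{steps}
\item {\bf Realization by a harmonic polynomial.}

Here we follow \cite{EP13,EHP}. After an isotopy, $L$ is analytic. Its normal bundle is trivial, so $L=\Theta^{-1}(0)$ for an analytic submersion $\Theta=(\Theta_1,\Theta_2)$ defined near $L$. The Cauchy--Kovalevskaya theorem provides real harmonic functions $\varphi_1,\varphi_2$ near $L$ such that $\varphi_k$ vanishes on $\{\Theta_k=0\}$ and has unit normal derivative there. Then $\varphi_1+i\varphi_2$ realizes $L$.

A thin closed tube around $L$ has connected complement. By Lemma~\ref{lem:walsh}, interior gradient estimates, and Lemma~\ref{lem:thom}, some harmonic polynomial $R$ realizes $L$. Let $k_0$ be its degree.

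\item {\bf Taylor polynomials off the axis.}

Let $x_0=(1,0,0)$. We claim that every harmonic polynomial of degree at most $k_0$ is the Taylor polynomial of order $k_0$ at $x_0$ of an element of $\cP$. If not, duality gives a nonzero harmonic polynomial $p$ with $p(\partial)P(x_0)=0$ for all $P\in\cP$.

For $\rho>0$ and $\zeta\in\C\setminus\{0\}$, consider
$$
\xi(\zeta)=\Big(\frac{\zeta-\zeta^{-1}}2,\ i\,\frac{\zeta+\zeta^{-1}}2,\ 1\Big),\qquad e^{\rho\,\xi(\zeta)\cdot x}=\exp\Big(\rho z+\frac\rho2(\zeta w-\zeta^{-1}\bar w)\Big).
$$
This function of $x$ is harmonic, since $\xi\cdot\xi=0$. Its Laurent coefficient of order $m$ in $\zeta$ lies in sector $m$. For $m\geq1$, that coefficient is a locally uniform limit of elements of $\cP$, namely of its Taylor polynomials at the origin. Applying $p(\partial)$ at $x_0$, we deduce that the Laurent series of
$$
\zeta\mapsto p(\rho\,\xi(\zeta))\exp\Big(\frac\rho2(\zeta-\zeta^{-1})\Big)
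$$
contains no positive powers.

This function is therefore bounded as $\zeta\to+\infty$. Its first factor is a Laurent polynomial and its second factor grows exponentially, so the first factor vanishes identically. Since $\rho$ is arbitrary, every homogeneous part of $p$ vanishes on the complex cone $\{\xi\cdot\xi=0\}$, and is thus divisible by $\xi\cdot\xi$. Being harmonic, $p$ is zero. The claim follows.

\item {\bf Rescaling.}

Write $R=\sum_{k\leq k_0}R_k$ with $R_k$ homogeneous of degree $k$. Choose $P_k\in\cP$ with $P_k(x_0+y)=R_k(y)+O(|y|^{k_0+1})$. For $P=\sum_k\eta^{-k}P_k$, we have
$$
P(x_0+\eta y)=R(y)+O(\eta)
$$
in $C^1$ on bounded sets. By Lemma~\ref{lem:thom}, $P$ realizes $L$ when $\eta>0$ is small.\qedhere
\end{steps}
\end{proof}

\subsection{Proof of Theorem~\ref{thm:knots}}

\begin{proof}
Let $P\in\cP$ realize $L$, and write $P=\sum_{j=1}^JP_j$ with $P_j$ homogeneous of degree $j$. Take $b_L=b_N$ with $N=2J$, and fix $\delta$ and $b$ as in Lemma~\ref{lem:spheroid}. The ground state $u_0$ of $E_\delta$ then lies in a sector $n\geq2J+1$.
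\begin{steps}
\item {\bf Construction of the sample.}

Each $P_j$ is a linear combination of the $Y_{jm}$ with $1\leq m\leq j<n$. By Lemmas~\ref{lem:response} and~\ref{lem:control}, there are smooth real vector fields $X_1,\dots,X_J$, vanishing on a ball $B$ around the origin, whose responses satisfy
$$
u_j'=P_j+O(|x|^{j+1}).
$$
For small $\eta>0$, set $t_j=\eta^{2J-j+1/2}$. Then $|t|\leq C\eta^{J+1/2}$, and Section~\ref{sec:shape} gives
$$
u_t=u_0+\sum_{j=1}^Jt_ju_j'+O(\eta^{2J+1})\quad\text{in }C^1(B).
$$
As functions of $y$, in $C^1$ on bounded sets,
$$
u_0(\eta y)=O(\eta^{2J+1}),\qquad t_ju_j'(\eta y)=\eta^{2J+1/2}\big(P_j(y)+O(\eta)\big).
$$
Consequently,
$$
\eta^{-2J-1/2}u_t(\eta y)=P(y)+O(\eta^{1/2}).
$$
By Lemma~\ref{lem:thom}, $u_t$ realizes $L$ for small $\eta$. The domains $\Omega_t$ converge to $E_\delta$ in $C^\infty$, so they are eventually strictly convex and lie in the prescribed neighborhood. Fixing such an $\Omega=\Omega_t$ proves (a).

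\item {\bf Passage to minimizers.}

We may assume that $\lambda(\Omega,b)<b$ and $|\Omega|<5\delta$. By \eqref{S3},
$$
2\lambda|\Omega|^{1/2}S_\Omega^2\leq C\lambda|\Omega|^{2/3}<C_0^2\,b\,\delta^{2/3}
$$
for a suitable absolute $C_0$. Thus \eqref{cond} holds, and (b) follows from Proposition~\ref{prop:onset} and Lemma~\ref{lem:thom}.

Finally, (a) and the two strict inequalities assumed at the start of this step persist under small changes of $(\Omega,b)$. This gives (c).\qedhere
\end{steps}
\end{proof}

\section{Antivortices}

We now prove Theorem~\ref{thm:anti}. In the plane, Lemma~\ref{lem:response} gives access to negative angular momenta as well, and we can describe the entire zero set.

\begin{proof}[Proof of Theorem~\ref{thm:anti}]
Set $Y_m=w^m$ for $m\geq0$ and $Y_m=\bar w^{|m|}$ for $m<0$, so that $p=w^n+\sum_{|m|<n}c_mY_m$. For $\Lambda\in\R$, the smooth solutions of $(H-\Lambda)f=0$ in sector $m$ are the multiples of a single function $Z_m^\Lambda=Y_m(1+O(r^2))$, which depends smoothly on $\Lambda$. For any smooth solution $f$ near the origin, its component in sector $m$ is $\gamma_m(f)Z_m^\Lambda$, where $\gamma_m(f)$ is the coefficient of $Y_m$ in the Taylor series of $f$.
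\begin{steps}
\item {\bf Choice of the field.}

By Lemma~\ref{lem:HL}, $\lambda_n(b)$ grows at most linearly. It therefore differs from each of the quadratic polynomials $(b/2-m)(b/2-n)$. By analyticity, we can fix $b\in(\beta_{n-1},\beta_n)$ such that
\begin{equation}\label{nonres}
(b/2-m)(b/2-n)\neq\lambda\qquad\text{for all }|m|<n .
\end{equation}
The same lemma gives $\lambda<b$ and $2n<b<2n+C\sqrt n$. We take $u_0=Z_n^\lambda=Ue^{in\theta}$. Its profile is positive on $(0,1)$, and $U(1)\neq0$ because $U'(1)=0$.

\item {\bf Prescribing the coefficients.}

For $t=(t_m)_{|m|<n}\in\C^{2n-1}$, let $X_t$ be a smooth vector field that depends $\R$-linearly on $t$, vanishes on a fixed ball $B$ around the origin, and satisfies
$$
X_t\cdot\nu=2\re\sum_{|m|<n}t_me^{i(m-n)\theta}.
$$
Let $u_t$ be the ground state of the image $\Omega_t$ of the disk under ${\rm id}+X_t$, normalized by $\gamma_n(u_t)=1$.

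By \eqref{response} and \eqref{nonres}, the response in sector $m$ is $\sigma_mt_mZ_m^\lambda$ with $\sigma_m\neq0$. The rest of the response is $O(|x|^n)$. Thus the smooth map $t\mapsto(\gamma_m(u_t))_{|m|<n}$ vanishes at $t=0$ and has the invertible differential $\operatorname{diag}(\sigma_m)$ there. For small $\eta>0$, the inverse function theorem provides $t=O(\eta)$ with
$$
\gamma_m(u_t)=\eta^{n-|m|}c_m\qquad(|m|<n).
$$
Moreover, $\gamma_{-n}(u_t)=O(\eta)$.

\item {\bf Location of the zeros.}

With $\lambda_t=\lambda(\Omega_t,b)$, the functions $u_t$ and $\sum_{|m|\leq n}\gamma_m(u_t)Z_m^{\lambda_t}$ have the same Taylor polynomial of order $n$. They are bounded in $C^{n+1}(B)$ uniformly in $\eta$. Hence $u_t(x)=\eta^np(x/\eta)+\mathcal E(x)$ on $B$, where
$$
|\mathcal E(x)|\leq C(\eta+|x|)^{n+1},\qquad|\nabla\mathcal E(x)|\leq C(\eta+|x|)^n .
$$

Choose $M\geq1$ such that $|p(y)|\geq|y|^n/2$ for $|y|\geq M$. For a small $r_0$ independent of $\eta$, the first estimate excludes zeros of $u_t$ in $\{M\eta\leq|x|\leq r_0\}$. There are none in $\overline\Omega_t\cap\{|x|\geq r_0\}$ either, by uniform convergence to $u_0$.

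On $\{|y|\leq M\}$, the function $\eta^{-n}u_t(\eta y)$ converges to $p$ in $C^1$. For small $\eta$, it thus has exactly one zero near each zero of $p$, nondegenerate and of the same degree, and no others. This proves (a).

For domains near the disk, $S_\Omega$ is bounded and $\lambda\leq Cn$, so \eqref{cond} holds when $\kappa\geq C_0\sqrt n$. Part (b) follows from the $C^1(\overline\Omega)$ convergence in Proposition~\ref{prop:onset}, and (c) follows from Section~\ref{sec:shape}.

\item {\bf A polynomial with $n^2$ zeros.}

Following Wilmshurst \cite{Wil}, let $w_0=e^{i\pi/(4n)}$ and
$$
p(w)=\re w^n+i\im(w-w_0)^n .
$$
This is $w^n$ plus a harmonic polynomial of lower degree. Its real part vanishes on $n$ lines through $0$, with directions $(2k+1)\pi/(2n)$. Its imaginary part vanishes on $n$ lines through $w_0$, with directions $k\pi/n$.

No line of one family is parallel to a line of the other, or passes through the center of the other family. Hence $p$ has exactly $n^2$ zeros, all nondegenerate. Their degrees add up to $n$, so $n(n+1)/2$ of them are positive and $n(n-1)/2$ are negative.\qedhere
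\end{steps}
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:film}]
Let $\omega$ and $b$ be given by Theorem~\ref{thm:anti} for Wilmshurst's polynomial. By separation of variables, the lowest eigenvalue on $\omega\times(-\sigma,\sigma)$ equals $\lambda(\omega,b)$ and is simple. Its eigenfunction is the planar ground state, independent of $x_3$. By \eqref{S3}, condition \eqref{cond} holds for small $\sigma$. Proposition~\ref{prop:onset} then gives uniqueness and $C^1$ convergence on compact subsets, under which nondegenerate zeros persist with their degrees.
\end{proof}

\begin{remark}\label{rem:sharp}
For $b\in(\beta_{n-1},\beta_n)$, the ground state $u$ of any smooth domain sufficiently $C^2$-close to the disk has at most $n^2$ zeros. Indeed, all its zeros lie near the origin. Treating $w$ and $\bar w$ as independent variables, interior analytic estimates extend $(u,\bar u)$ to a holomorphic map on a fixed bidisk of $\C^2$. This map is uniformly close to the extension of $(u_0,\bar u_0)$, whose components are $w^n$ and $\bar w^n$ times nonvanishing factors. The latter map has a single zero, of multiplicity $n^2$, and Rouch\'e's theorem in two variables gives the bound.
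\end{remark}

\end{document}
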